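\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\uE}{\underline{E}}
\newcommand{\oE}{\overline{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sh}{sh}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
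\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Interval Spectrum for Multi-Frequency Operators]{Interval Spectrum for Multi-Frequency Quasiperiodic Schr\"odinger Operators with Large Analytic or Smooth Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quasiperiodic Schr\"odinger operators on $\Z$ with $d\ge2$ frequencies. For every real analytic potential that is not a function of a single linear form, we show that the spectrum is an interval outside a set of frequencies whose measure tends to zero as the coupling grows. For every Diophantine frequency and a prevalent $C^r$ potential, $1\le r\le\infty$, we show that the spectrum is an interval at all large couplings. This proves the conjecture of Chulaevsky and Sinai for smooth potentials, with genericity understood in the sense of measure. Both results follow from one criterion, stated in terms of projections of the set of doubly resonant phases.
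\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

The geometry of the spectrum of a quasiperiodic Schr\"odinger operator on $\Z$ depends on the number of frequencies. For one frequency and a non-constant analytic potential, the spectrum is a Cantor set when the Lyapunov exponent is positive, and hence at large coupling \cite{SorSpe91}. Goldstein and Schlag \cite{GolSch11} proved this for almost every frequency; see \cite{HanSchYan26} for all Diophantine frequencies and for an account of recent progress. Chulaevsky and Sinai \cite{ChuSin89} conjectured that with two frequencies the gaps disappear, so that a generic smooth potential at large coupling has an interval as its spectrum.

Goldstein, Schlag and Voda \cite{GSV} obtained interval spectrum for Diophantine frequencies and a class $\mathfrak G$ of analytic potentials. The members of $\mathfrak G$ are Morse functions with unique global extrema. Their level sets must also be quantitatively transversal to their own translates and to constant vector fields. The genericity of $\mathfrak G$ among trigonometric polynomials is the subject of a preprint of Piao \cite{Pia26}. To our knowledge the problem has remained open for general analytic potentials, and in the smooth category in which it was posed. Here we determine exactly which analytic potentials have interval spectrum for most frequencies, and we prove the conjecture for prevalent smooth potentials.

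The mechanism is the following. As the phase moves along a path from $\{V<E\}$ to $\{V>E\}$, an eigenvalue localized near the origin passes through the rescaled energy $E$. On a larger interval this crossing can be lost only through a \emph{double resonance}, when a distant part of the lattice has an eigenvalue close to $E$ at the same phase. The resonant phases lie near a hypersurface. One therefore expects the doubly resonant ones to lie near a set of codimension two, which a typical path misses. We turn this into a criterion whose proof only counts eigenvalues. It needs neither their separation nor their derivatives, so degenerate extrema cause no difficulty.

The expectation fails when the resonant hypersurface shares a piece with its translate by some vector $h$. For analytic potentials we show by Fourier analysis that such $h$ are rare, even after taking the union over all energies, unless the hypersurface has flat pieces. These are excluded by a large deviations estimate on hyperplanes. The delicate case is that of a potential which is itself constant on a hyperplane. There one has to show that the hopping term bends the hypersurface.

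Several ingredients come from earlier work. Intervals in the spectrum were constructed by avoiding double resonances along level sets in \cite{Kru12,KarSht19,GSV}. The use of all shifts $h$, and of Cartan's estimate along a hypersurface, is taken from \cite{GSV}. Large deviations estimates on line segments appear in \cite{BouKac19}, and the semialgebraic elimination of frequencies is due to Bourgain and Goldstein \cite{BouGol00,Bou05}. Chulaevsky \cite{Chu12} and Chulaevsky and Sodin \cite{ChuSod19} used random sampling functions to prove localization. Our Lemmas~\ref{lem:wegner} and~\ref{lem:random}(a) follow their approach.

\medskip
Let $\T=\R/\Z$ and $d\ge 2$. For $V:\T^d\to\R$ and $\lambda>0$ set
\begin{equation}\label{eq:H}
[H_\lambda(x)\psi](n)=-\psi(n+1)-\psi(n-1)+\lambda V(x+n\omega)\psi(n).
\end{equation}
We call $\omega\in\T^d$ Diophantine if for some $a>0$, $b>d$,
\begin{equation}\label{eq:DC}
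\|k\cdot\omega\|\ge a|k|^{-b},\qquad k\in\Z^d\setminus\{0\}.
\end{equation}
For such $\omega$ and continuous $V$, the spectrum of $H_\lambda(x)$ is a set $\cS_\lambda(V,\omega)$ independent of $x$.

\begin{defi}
A real analytic $V$ on $\T^d$ is \emph{multi-frequency} if it is not of the form $v(k\cdot x)$ with $k\in\Z^d$ and $v:\T\to\R$.
\end{defi}

\begin{thm}\label{thm:A}
Let $V$ be any multi-frequency real analytic potential.

\smallskip\noindent(a) As $\lambda\to\infty$,
\[
\mes\{\omega\in\T^d:\cS_\lambda(V,\omega)\text{ is not an interval}\}\to0 .
\]
(b) For almost every $\omega$, the set of $\lambda\ge1$ for which $\cS_\lambda(V,\omega)$ is not an interval has finite measure with respect to $d\lambda/\lambda$.
\end{thm}

For the second result let $\xi_k,\xi'_k$ be independent standard Gaussian variables and
\begin{equation}\label{eq:W}
W(x)=\sum_{k\in\Z^d}e^{-\log^2(2+|k|)}\big(\xi_k\cos2\pi k\cdot x+\xi_k'\sin2\pi k\cdot x\big).
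\end{equation}
Almost surely $W\in C^\infty(\T^d)$. A Borel subset of $C^r(\T^d)$ is \emph{prevalent} if all its translates have full measure for one compactly supported probability measure \cite{HunSauYor92}.

\begin{thm}\label{thm:B}
Let $\omega$ be any Diophantine frequency and $V_0$ any Lipschitz function on $\T^d$. Almost surely there is $\lambda_0$ such that $\cS_\lambda(V_0+W,\omega)$ is an interval for all $\lambda\ge\lambda_0$. Consequently, for $1\le r\le\infty$, the potentials whose spectrum is an interval at all large couplings are prevalent in $C^r(\T^d)$.
\end{thm}

\begin{remark}
(a) The hypothesis of Theorem~\ref{thm:A} is necessary for non-constant $V$. Indeed, if $V=v(k\cdot x)$, then for large $\lambda$ and almost every $\omega$ the spectrum is a Cantor set. The theorem covers, for instance, $\cos2\pi x_1+s\cos 2\pi x_2$ for all $s\neq0$, including the values $s=\pm1$ left open in \cite{GSV}.

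\smallskip\noindent(b) For $V\in\mathfrak G$ the theorem of \cite{GSV} excludes no Diophantine frequency, and in this respect it says more than Theorem~\ref{thm:A}. For general $V$ an exclusion is unavoidable. For each Diophantine $\omega$ there is a multi-frequency trigonometric polynomial with a gap at all large couplings (Proposition~\ref{prop:ex1}). We do not know whether the exceptional set in Theorem~\ref{thm:A}(b) is bounded for almost every $\omega$.

\smallskip\noindent(c) For $r=1$, prevalence cannot be replaced by Baire genericity: the prevalent set of Theorem~\ref{thm:B} is meagre in $C^1$ (Proposition~\ref{prop:ex2}). In $C^0$, Cantor spectrum is Baire generic by \cite{AviBocDam09}. We leave the Baire category question open for $r\ge2$.
\end{remark}

The criterion is Theorem~\ref{thm:C} in Section~\ref{sec:scheme}, and the tools we need are collected in Section~\ref{sec:tools}. Sections~\ref{sec:hyper} and~\ref{sec:elim} contain the estimates specific to analytic potentials. In Section~\ref{sec:verify} we check the hypotheses of the criterion in both settings. The main theorems are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:ex} contains the two examples.

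\section{Basic Tools}\label{sec:tools}

We put $\ep=\lambda^{-1}\le1$ and work with $H(x)=\ep H_\lambda(x)$, where $V$ is at least Lipschitz. Let $\cS$ be its spectrum, $\uE=\min\cS$ and $\oE=\max\cS$. Then
\[
[\min V,\max V]\subset[\uE,\oE]\subset\cI:=[\min V-2\ep,\max V+2\ep].
\]
For a finite set $I\subset\Z$, let $H_I(x)$ be the Dirichlet restriction of $H(x)$; its spectrum lies in $[\uE,\oE]$. We write
\[
G_I=(H_I(x)-E)^{-1},\qquad D_I=\det(H_I(x)-E),
\]
and $\nu_I$ for the number of eigenvalues of $H_I(x)$ below $E$. An interval $I$ is \emph{$t$-resonant} at $x$ if $x$ belongs to
\[
\cR_I(E,t)=\{x:\dist(E,\spec H_I(x))\le e^{-t}\}.
\]
A subscript $N$ stands for $[0,N)$. Note that $\cR_{I+n}=\cR_I-n\omega$. We also set
\[
\cR_N(E,t;h)=\cR_N(E,t)\cap(\cR_N(E,t)-h).
\]
The length $|I|$ of an interval is its number of sites, cubes are parallel to the axes, and $e(s)=e^{2\pi is}$. Positive constants $c,C$ may change from line to line and do not depend on $\lambda$.

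\subsection{Consequences of Poisson's Formula}
Fix $x$ and $E$. If $(H-E)\psi=\phi$ on $I=[p,q]$, then
\begin{equation}\label{eq:poisson}
\psi(m)=(G_I\phi)(m)+\ep G_I(m,p)\psi(p-1)+\ep G_I(m,q)\psi(q+1),\quad m\in I.
\end{equation}

\begin{lemma}\label{lem:cover}
Suppose each $m\in I$ lies in an interval $I_m\subset I$ with $2\le|I_m|\le M$ and $\|G_{I_m}\|\le K$. Suppose also that $|G_{I_m}(m,p)|\le1/4$ for each endpoint $p$ of $I_m$ that is not an endpoint of $I$. Then $\|G_I\|\le2MK$.
\end{lemma}
\begin{proof}
By \eqref{eq:poisson}, $\|\psi\|_\infty\le MK\|(H_I-E)\psi\|_\infty+\frac12\|\psi\|_\infty$. The $\ell^2$ operator norm of a symmetric matrix is at most its $\ell^\infty$ operator norm.
\end{proof}

When we cover $I$ by subintervals of length $N$, we choose $I_m$ so that the endpoints in question are at distance at least $N/3$ from $m$.

An interval $J$ is a \emph{$t$-barrier} if it contains two sites $j,j+1$ such that
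\[
|\psi(j)|+|\psi(j+1)|\le e^{-t}\|\psi\|_\infty
\]
for every $\psi\in\ell^\infty(\Z)$ with $(H-E)\psi=0$ on $J$. An interval containing a $t$-barrier is again one.

\begin{lemma}\label{lem:barrier}
If a $t$-barrier lies strictly between $m,n\in I$, then $|G_I(m,n)|\le e^{-t}\|G_I\|^2$.
\end{lemma}
\begin{proof}
Let $m<n$, $\psi=G_I\delta_n$, and $\psi'=\psi\mathbf 1_{(-\infty,j]}$. Then $(H_I-E)\psi'=\ep(\psi(j+1)\delta_j-\psi(j)\delta_{j+1})$ has norm at most $e^{-t}\|G_I\|$, and $\psi'(m)=G_I(m,n)$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\Lambda=[p,q]$ and $\Lambda'=[p',q']$, with $p'<p$, $q<q'$, $|\Lambda|>2\ell$. Put
\[
\Lambda^-=[p',p+\ell),\qquad \Lambda^+=(q-\ell,q'],\qquad J^\pm=\Lambda^\pm\cap\Lambda .
\]
Assume that $G_\Lambda,G_{\Lambda^\pm},G_{J^\pm}$ have norms at most $K$, where $K\ge1$. Assume also that the entry of $G_{J^\pm}$ joining the two ends of $J^\pm$ has modulus at most $1/(4K)$. Then $\|G_{\Lambda'}\|\le20K^3$ and
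\[
\nu_{\Lambda'}=\nu_\Lambda+\sum_\pm(\nu_{\Lambda^\pm}-\nu_{J^\pm}).
\]
\end{lemma}
\begin{proof}
Let $S$ be the Schur complement obtained from $H_{\Lambda'}-E$ by eliminating $J^-\cup J^+$. It acts on three intervals. Its diagonal blocks are the corresponding Schur complements for $\Lambda^-,\Lambda,\Lambda^+$. Their inverses are submatrices of $G_{\Lambda^-},G_\Lambda,G_{\Lambda^+}$, so they have norms at most $K$. The off-diagonal part of $S$ has norm at most $1/(2K)$. Hence $\|S^{-1}\|\le2K$, and $S$ has as many negative eigenvalues as its block diagonal part. Inertia is additive under Schur complements, so
\[
\nu_{\Lambda'}-\nu_{J^-}-\nu_{J^+}=(\nu_{\Lambda^-}-\nu_{J^-})+(\nu_\Lambda-\nu_{J^-}-\nu_{J^+})+(\nu_{\Lambda^+}-\nu_{J^+}).
\]
The block inversion formula gives $\|G_{\Lambda'}\|\le K+2K(1+2K)^2$.
\end{proof}

\subsection{Shadows}
Let $\pi_i$ be the projection that forgets the $i$-th coordinate. The \emph{shadow} of a $\sigma$-compact set $X\subset\T^d$ is
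\[
\sh X=\sum_{i=1}^d\mes_{d-1}\pi_i(X).
\]
It is subadditive and translation invariant. The \emph{staircase} from $x$ to $x'$ in $\R^d$ is the path that changes the coordinates one at a time, in order.

\begin{lemma}\label{lem:path}
Choose $x,x'$ independently and uniformly from two cubes with sides in $[r,1]$. The staircase from $x$ to $x'$ meets $X$ with probability at most $r^{1-d}\sh X$.
\end{lemma}
\begin{proof}
The image of the $i$-th step under $\pi_i$ is a random point of $\T^{d-1}$ with density at most $r^{1-d}$.
\end{proof}

The rest of this section is needed only for analytic potentials.

\subsection{Cartan's Estimate}
The next lemma is standard. It follows from the one-variable estimate \cite[Lecture~11]{Lev96}, applied on the segments issuing from a point where $|F|$ is maximal.

\begin{lemma}\label{lem:cartan}
Let $D\subset\R^n$ be a ball of radius $r$. Let $F$ be holomorphic with $|F|\le1$ in the complex $\varrho r$-neighborhood of $D$, and let $\sup_D|F|\ge e^{-K}$, $K\ge1$. Then for $M\ge1$,
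\[
\mes\{y\in D:|F(y)|\le e^{-KM}\}\le Ce^{-cM}\mes D,
\]
where $c,C$ depend only on $n$ and $\varrho$.
\end{lemma}

In particular, for non-constant analytic $V$ and all $E\in\R$, $\delta>0$,
\begin{equation}\label{eq:sublevel}
\mes\{x\in\T^d:|V(x)-E|\le\delta\}\le C\delta^c .
\end{equation}

\subsection{Large Deviations Estimates}
We use three consequences of the large deviations theorem. They are Corollary~2.7, Corollary~2.13 and Lemma~2.8 of \cite{GSV}, with the dependence on $\lambda$ supplied by Proposition~3.4 and Remark~3.5 there. We have rescaled the operator and decreased the exponents.

\begin{prop}\label{prop:GSV}
Let $V$ be analytic and non-constant, and let $\omega$ satisfy \eqref{eq:DC}. There are $\tau\in(0,1)$, $C_0$ and $\lambda_1$, depending only on $V,a,b$, with the following property. For $\lambda\ge\lambda_1$, $N\ge(\log\lambda)^{C_0}$ and $E\in\cI$ there is a number $\cL$ such that for all $x\in\T^d$:
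\begin{enumerate}
\item[(i)] $\log|D_N(x+iy,E)|\le\cL+N^{1-\tau}$ for $|y|<1/N$;
\item[(ii)] if $\|G_N\|\le\exp(N^\tau)$, then $\log|D_N|\ge\cL-N^{1-\tau}$;
\item[(iii)] if $\log|D_N|\ge\cL-N^{1-\tau/2}$, then
\begin{equation}\label{eq:regular}
|G_N(m,n)|\le e^{N/10-|m-n|}\quad\text{for all }m,n.
\end{equation}
\end{enumerate}
\end{prop}

\subsection{Semialgebraic Sets}
A semialgebraic set has degree at most $B$ if it is described by $s$ polynomials of degree at most $B/s$. The following facts hold with $C$ depending only on the number of variables; see \cite[Ch.~9]{Bou05} and \cite{BPR06}.
\begin{enumerate}
\item[(S1)] A set defined from sets of degree $B$ by a fixed first-order formula has degree at most $B^C$. It meets each line in at most $B^C$ intervals.
\item[(S2)] A subset of $[0,2]^n$ of degree $B$ that contains no cube of side $r$ has measure at most $B^Cr$.
\item[(S3)] Let $\Gamma\subset\R\times\R^{n-1}$ have degree $B$ and finite fibers over $\R^{n-1}$. Over the complement of a null set, $\Gamma$ is a disjoint union of at most $B^C$ graphs of smooth functions on open sets. Each graph has degree at most $B^C$.
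\end{enumerate}
To obtain (S2) from (S1), replace the set $X$ by $\{x:x+[0,r]e_i\subset X\}$ for $i=1,\dots,n$ in turn. Each step loses measure at most $B^Cr$.

\begin{lemma}[{\cite[Lem.~9.9]{Bou05}}]\label{lem:steep}
Let $S\subset[0,1]^d\times[0,1]^d$ have degree $B$ and measure less than $\eta$, with $\log B\ll\log(1/\eta)$, and let $\delta>\eta^{1/(2d)}$. Then $S=S_1\cup S_2$, where the projection of $S_1$ to the first factor has measure less than $B^C\delta$, and
\[
\mes_d(S_2\cap\Pi)<B^C\delta^{-1}\eta^{1/(2d)}
\]
for every affine $d$-plane $\Pi$ with $\max_{j\le d}|\mathrm{Proj}_\Pi e_j|<\delta/100$.
\end{lemma}

Let $N\ge1$ and let $t$ be large. Truncating the Fourier series of $V$, and then the Taylor series of the exponentials, gives a real polynomial $\tilde V$ of degree at most $(N+t)^3$ with $|V-\tilde V|\le e^{-t}$ on $[0,N+2]^d$. For $\omega\in[0,1]^d$ let $\tilde H_N$, $\tilde G_N$ be formed with $\tilde V$. For $Q\subset\R$ put
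\[
\tilde\cR(Q)=\{x\in[0,2]^d:\spec\tilde H_N(x)\cap Q\ne\emptyset\},
\]
and let $\tilde\cR_E=\tilde\cR([E-2e^{-t},E+2e^{-t}])$. The condition $x\in\tilde\cR_E$ is semialgebraic of degree at most $(N+t)^C$ in $(x,E,\omega,\ep)$, and
\begin{equation}\label{eq:sandwich}
\cR_N(E,t)\cap[0,2]^d\subset\tilde\cR_E\subset\cR_N(E,t-2).
\end{equation}

\section{Inductive Scheme}\label{sec:scheme}

In this section $V$ is Lipschitz and $\omega$ is Diophantine. Fix integers $A\ge2$, $t_0$, $T$, and a number $\sigma\in(0,1)$. The scales are
\[
N_t=t^{2A},\qquad \ell_t=N_t^A,\qquad L(t)=\exp(\log^2t).
\]
The function $L(t)$ grows faster than any power of $t$ and more slowly than any $\exp(t^c)$. The conditions below are required for all $x\in\T^d$, all $E\in\cI$, and integers $t$.

\medskip\noindent\textbf{(A)} For $t\ge t_0$, every interval of length $t^A$ is a $t$-barrier.

\medskip\noindent\textbf{(B)} For $t\ge t_0$ and $t\le N\le L(t)$, $\mes\cR_N(E,t)\le\exp(-t^\sigma)$.

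\medskip\noindent\textbf{(C)} For $t\ge t_0$ and $t\le N\le L(t)$, there is $0\le n\le N^A$ with $x+n\omega\notin\cR_N(E,t)$.

\medskip\noindent\textbf{(D)} For $t\ge T$ and $\ell_t\le n\le2L(t)$, $\sh\cR_{N_t}(E,t;n\omega)\le\exp(-t^\sigma)$.

\medskip\noindent\textbf{(E)} For $1\le n\le L(T)$, $\sh\cR_1(E,T-2;n\omega)\le\exp(-T^\sigma)$.

\begin{thm}\label{thm:C}
There is $T_0$, depending only on $A,\sigma,t_0,d$ and the Lipschitz constant of $V$, with the following property. If $T\ge T_0$, $\ep\le e^{-T}$, and {\rm(A)--(E)} hold, then $\cS=[\uE,\oE]$.
\end{thm}

We assume the hypotheses for the rest of the section, with $T$ large and $t\ge T$. Condition (A) for $7t$ and Lemma~\ref{lem:barrier} give
\begin{equation}\label{eq:decay}
\|G_I\|\le e^{2t},\ |m-n|\ge N_t/3\quad\Longrightarrow\quad|G_I(m,n)|\le e^{-3t}.
\end{equation}
By Lemma~\ref{lem:cover} it follows that for $|I|\ge N_t$,
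\begin{equation}\label{eq:pave}
I\text{ has no $t$-resonant subinterval of length }N_t\quad\Longrightarrow\quad\|G_I\|<e^{2t}.
\end{equation}

Fix $E\in(\uE,\oE)$. Let $\cD_t$ be the set of phases at which $[-L(t),L(t)]$ contains two $t$-resonant intervals of length $N_t$ whose left endpoints differ by at least $\ell_t$. Let $\cD_{\ge t}=\bigcup_{t'\ge t}\cD_{t'}$. By (D),
\begin{equation}\label{eq:shD}
\sh\cD_{\ge t}\le\sum_{t'\ge t}9L(t')^2\exp(-t'^\sigma)\le\exp(-t^\sigma/2).
\end{equation}

\begin{defi}
A \emph{$t$-crossing} consists of a path $\gamma$ in $\T^d$ and an interval $\Lambda=[p,q]\subset[-L(t)/2,L(t)/2]$ with $|\Lambda|>6\ell_t$, such that:
\begin{enumerate}
\item the \emph{collars} $[p,p+3\ell_t)$ and $(q-3\ell_t,q]$ are not $t$-resonant at any point of $\gamma$;
\item $\Lambda$ is not $t$-resonant at either end of $\gamma$, and $\nu_\Lambda$ takes different values at the two ends.
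\end{enumerate}
\end{defi}

\begin{prop}\label{prop:step}
If $(\gamma,\Lambda)$ is a $t$-crossing and $\gamma$ misses $\cD_t$, then some subpath of $\gamma$ carries a $7t$-crossing.
\end{prop}
\begin{proof}
Consider the continuous function $g=\dist(E,\spec H_\Lambda)$ on the parameter interval of $\gamma$. Its zero set is covered by finitely many components of $\{g<e^{-2t}\}$, and $\nu_\Lambda$ is locally constant off the zero set. So the closure of one of these components gives a subpath $\gamma'$ at whose ends $\nu_\Lambda$ differs. We have $g\le e^{-2t}$ on $\gamma'$, with equality at the ends.

Let $x\in\gamma'$. We claim that $[p+2\ell_t,q-2\ell_t]$ contains a $t$-resonant interval of length $N_t$. If not, cover the sites within $5\ell_t/2$ of $p$ or $q$ by the collars, and the other sites by centered intervals of length $N_t$. Then \eqref{eq:decay} and Lemma~\ref{lem:cover} give $\|G_\Lambda\|\le6\ell_te^t<e^{2t}$, a contradiction.

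Put $\Lambda'=[p-3\ell_{7t},q+3\ell_{7t}]\subset[-L(t),L(t)]$, and define $\Lambda^\pm,J^\pm$ as in Lemma~\ref{lem:glue} with $\ell=\ell_t$. Since $x\notin\cD_t$, the claim shows that $\Lambda^\pm$ has no $t$-resonant subinterval of length $N_t$. By \eqref{eq:pave}, the Green functions of $\Lambda^\pm$, of $J^\pm$, and of the two components of $\Lambda'\setminus\Lambda$ have norms less than $e^{2t}$ along $\gamma'$. These two components are the new collars. Moreover, $\nu_{\Lambda^\pm}$ and $\nu_{J^\pm}$ are constant on $\gamma'$.

By \eqref{eq:decay}, Lemma~\ref{lem:glue} applies at the ends of $\gamma'$ with $K=e^{2t}$. There $\|G_{\Lambda'}\|\le20e^{6t}<e^{7t}$, and the two values of $\nu_{\Lambda'}$ differ.
\end{proof}

It remains to start the induction. In the bulk of the spectrum this is done at the scale $T$. Near the edges the initial scale depends on the energy.

\begin{prop}\label{prop:start}
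For some $t\ge T$ there is a $t$-crossing whose path misses $\cD_{\ge t}$.
\end{prop}
\begin{proof}
Define $u$ by $e^{-u}=\min(E-\uE,\oE-E)$.

\smallskip\noindent\emph{The bulk: $u\le T^{\sigma/2}$.} Let $\delta=e^{2-T}$. Near the extrema of $V$ there are cubes of side $c\exp(-T^{\sigma/2})$ on which $V<E-\delta$ and $V>E+\delta$, respectively. By Lemma~\ref{lem:path}, \eqref{eq:shD} and (E), they are joined by a staircase that misses $\cD_{\ge T}$ and all the sets
\[
\{x:|V(x)-E|\le\delta,\ |V(x+n\omega)-E|\le\delta\},\qquad0<|n|\le L(T).
\]
Let $\gamma$ be a subpath on which $V-E$ runs from $-\delta$ to $\delta$ within $[-\delta,\delta]$, and let $\Lambda=[-3\ell_T,3\ell_T]$. Along $\gamma$, the diagonal entries of $H_\Lambda-E$ at sites $n\ne0$ exceed $\delta$ in modulus and keep their signs. The off-diagonal part has norm at most $2\ep<\delta-e^{-T}$. Hence $(\gamma,\Lambda)$ is a $T$-crossing.

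\smallskip\noindent\emph{The edges: $u>T^{\sigma/2}$.} We treat $E=\uE+e^{-u}$; at the upper edge one counts the eigenvalues above $E$ instead. Put
\[
t=\lceil u^{2/\sigma}\rceil\ge T,\qquad s=\lfloor u^{\sigma/2}\rfloor .
\]
The lengths of the intervals chosen below lie between $t$ and a fixed power of $s$. So (B) and (C) apply to them at each of the levels $s$, $\lfloor u\rfloor$ and $t$.

There is a phase $x_0\in\cR_{N_t}(\uE,t)$. Otherwise \eqref{eq:pave} would give $\|(H-\uE)\psi\|\ge e^{-2t}\|\psi\|$ for all finitely supported $\psi$, contradicting $\uE\in\cS$. Thus $H_{N_t}(x)$ has an eigenvalue below $E$ for all $x$ in a cube $Q$ of side $ce^{-u}$ centered at $x_0$.

By (C), on each side of $[0,N_t)$ and within distance $2(3\ell_t)^A$ of it, there is an interval of length $3\ell_t$ that is not $s$-resonant at $x_0$. These two intervals are not $t$-resonant anywhere on a cube $Q'\supset Q$ of side $ce^{-s}$. Let $\Lambda$ be their convex hull. By the min-max principle, $\nu_\Lambda\ge1$ on $Q$. On the other hand, $\spec H_\Lambda\subset[E-e^{-u},\infty)$. Therefore, outside $\cR_\Lambda(E,\lfloor u\rfloor)$, we have $\nu_\Lambda=0$ and $\Lambda$ is not $t$-resonant.

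Choose $x\in Q$ and $x'\in Q'$ at random. Consider the events that $x\in\cR_\Lambda(E,t)$, that $x'\in\cR_\Lambda(E,\lfloor u\rfloor)$, and that the staircase from $x$ to $x'$ meets $\cD_{\ge t}$. By (B), \eqref{eq:shD} and Lemma~\ref{lem:path}, their total probability is at most
\[
Ce^{du-u^2}+Ce^{ds-\lfloor u\rfloor^\sigma}+Ce^{du-u^2/2}<1 .
\]
The staircase stays in $Q'$, so outside these events it forms a $t$-crossing with $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The two propositions give $t$-crossings for arbitrarily large $t$. At some point of such a crossing, $E$ is an eigenvalue of $H_\Lambda$. By \eqref{eq:poisson} and \eqref{eq:decay}, applied to the collars, its normalized eigenvector is at most $e^{-3t}$ in modulus at both ends of $\Lambda$. Hence $\dist(E,\cS)\le2e^{-3t}$, and so $E\in\cS$.
\end{proof}

\section{Large Deviations Along Hyperplanes}\label{sec:hyper}

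In this section and the next, $V$ is a multi-frequency analytic potential. A \emph{disk} is a set $P=\{x_0+Oy:\|y\|\le1\}$, where $x_0\in\T^d$ and $O:\R^{d-1}\to\R^d$ is a linear isometry. We write $\mes_PX$ for the measure of the set of those $y$ with $x_0+Oy\in X$. Our goal is Proposition~\ref{prop:hyper}, which shows that the resonant phases fill only a small part of any disk. The obstacle comes from \emph{level hyperplanes}, by which we mean hyperplanes on which $V$ is constant.

\begin{lemma}\label{lem:level}
Modulo $\Z^d$ there are finitely many level hyperplanes, each of the form $k\cdot x\equiv c$ with $k$ primitive. If $\delta$ is small and $\sup_P|V-E|\le\delta$, then $(x_0,O,E)$ is within $\delta^c$ of a triple $(x_0',O',E')$ such that $V\equiv E'$ on $x_0'+O'\R^{d-1}$.
\end{lemma}
\begin{proof}
A hyperplane that is not of the stated form is dense in $\T^d$, and $V$ is not constant. Suppose that infinitely many directions $k$ occur. Non-parallel hyperplanes intersect, so $V$ takes the same value on all of them. Their union is dense, which is again impossible. If infinitely many values of $c$ occur for one $k$, then the derivatives of $V$ along $k^\perp$ vanish identically, and $V=v(k\cdot x)$.

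The last assertion is the {\L}ojasiewicz inequality \cite{BieMil88} for the analytic function $(x_0,O,E)\mapsto\int_{\|y\|\le1}(V(x_0+Oy)-E)^2dy$ on a compact set of parameters.
\end{proof}

Given a level hyperplane, we can make a unimodular change of variables, translate, and subtract a constant from $V$, so that
\begin{equation}\label{eq:coords}
x=(\xi,y)\in\T\times\T^{d-1},\quad\omega=(\alpha,\beta),\quad V(\xi,y)=\xi^mg_m(y)+O(\xi^{m+1}),
\end{equation}
with $m\ge1$ and $g_m\not\equiv0$. The next lemma says that the second order correction to the eigenvalue bends this hyperplane.

\begin{lemma}\label{lem:bend}
Assume \eqref{eq:coords}, and let $\theta_\pm\in\{0,1\}$ be not both zero. For almost every $(\alpha,\beta)$ there is no sequence $(\ep,\xi,E)\to0$, $\ep>0$, along which
\begin{equation}\label{eq:flat}
V(\xi,y)-E=\ep^2\sum_\pm\frac{\theta_\pm}{V(\xi\pm\alpha,y\pm\beta)-E}+o(\ep^3)\quad\text{for almost every }y .
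\end{equation}
\end{lemma}
\begin{proof}
Put $U=1/V$, and let $\Xi$ be the cofinite set of $\alpha\in\T$ for which neither of $V(\pm\alpha,\cdot)$ vanishes identically. Let $\xi^lg(y)$ be the first term of the Taylor expansion of $V$ in $\xi$ that depends on $y$. It exists because $V$ is multi-frequency.

Suppose \eqref{eq:flat} holds with $\alpha\in\Xi$. Subtract its values at two points $y,y'$ and divide by $\ep^2$. The left side becomes $\xi^l\ep^{-2}(g(y)-g(y')+o(1))$, and the right side converges. So $\xi^l\ep^{-2}$ converges, and
\begin{equation}\label{eq:span}
\theta_+U(\alpha,y+\beta)+\theta_-U(-\alpha,y-\beta)=c_0+c_1g(y)
\end{equation}
for some numbers $c_0,c_1$. Write $V_\pm=V(\pm\alpha,\cdot\pm\beta)$. The existence of such $c_0,c_1$ is equivalent to the vanishing of the Gram determinant of $\theta_+V_-+\theta_-V_+$, $V_+V_-$ and $gV_+V_-$. This determinant is analytic in $(\alpha,\beta)$. If it is not identically zero, we are done. We may therefore assume that \eqref{eq:span} holds for all $\alpha\in\Xi$ and all $\beta$, with $c_0,c_1$ depending on them.

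This determines the form of $V$. If one of $\theta_\pm$ vanishes, then all translates of $U(\alpha,\cdot)$ lie in the span of $1$ and $g$. But the constants and the translates of a non-constant real periodic function span a space of dimension at least three. So $V$ would not depend on $y$. Hence $\theta_+=\theta_-=1$.

Given $y_1$, choose $\beta$ with $V(-\alpha,y_1-2\beta)\ne0$. Then \eqref{eq:span} shows that $U(\alpha,\cdot)$ is bounded near $y_1$. Thus $V(\alpha,\cdot)$ has no zeros, and we can take Fourier coefficients in $y$:
\[
\hat U(\alpha,j)e(j\cdot\beta)+\hat U(-\alpha,j)e(-j\cdot\beta)=c_1(\alpha,\beta)\hat g(j),\qquad j\ne0 .
\]
Fix $j_0\ne0$ with $\hat g(j_0)\ne0$. Then $c_1(\alpha,\cdot)$ is a combination of $e(\pm j_0\cdot\beta)$, and so $\hat U(\alpha,j)=0$ for $j\ne0,\pm j_0$. With $z=e(j_0\cdot y)$ we have shown that
\[
U(\xi,y)=u_0(\xi)+u(\xi)z+\overline{u(\xi)}\,\bar z,\qquad\xi\in\Xi .
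\]
The function $u$ is analytic on $\Xi$. It vanishes on no interval, since $V$ depends on $y$.

Let $v_j(\xi)$ be the coefficient of $z^j$ in $V(\xi,\cdot)$. For $\xi\in\Xi$, the function $V(\xi,\cdot)$ is a non-zero multiple of a Poisson kernel in $z$, so
\begin{equation}\label{eq:geom}
v_0v_2=v_1^2 .
\end{equation}
The $v_j$ are analytic and $v_0\not\equiv0$. Hence $\varkappa=\lim_{\xi\to0}v_1/v_0^2$ exists in $\C\cup\{\infty\}$, and it does not depend on $\omega$.

Now suppose again that \eqref{eq:flat} holds with $\alpha\in\Xi$. We check that it holds uniformly in $y$. As $\xi\to0$, the trigonometric polynomials $w_\xi=\xi^mU(\xi,\cdot)$ converge to $1/g_m$ on $\{g_m\neq0\}$. They have degree at most one in $z$, so they converge uniformly to a limit $w_0$. This limit has no zeros, because $w_0g_m=1$. Multiply the error term in \eqref{eq:flat} by
\[
w_\xi(y)\prod_\pm\big(1-EU(\xi\pm\alpha,y\pm\beta)\big),
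\]
a factor whose modulus is bounded above and below. The product is a trigonometric polynomial of degree at most three in $z$. It is $o(\ep^3)$ at seven fixed values of $z$, and hence uniformly.

We can now compare the coefficients of $1,z,z^2$ in \eqref{eq:flat}, using $1/(V-E)=U+EU^2+O(E^2)$. With $b_\pm=u(\pm\alpha)e(\pm j_0\cdot\beta)$, $p=b_++b_-$ and $q=b_+^2+b_-^2$, we get
\[
v_0=E+O(\ep^2),\qquad v_1=\ep^2(p+o(1)),\qquad v_2=\ep^2E(q+o(1))+o(\ep^3).
\]
If $pq\ne0$, then \eqref{eq:geom} gives $E^2/\ep^2\to p^2/q$, and therefore $v_1/v_0^2\to q/p$. So either $pq=0$, or $\varkappa$ is finite and $q=\varkappa p$. When $u(\alpha)\ne0$, each of $p$, $q$ and $q-\varkappa p$ is a non-zero trigonometric polynomial in $\beta$. Thus $(\alpha,\beta)$ lies in a null set.
\end{proof}

\begin{lemma}\label{lem:base}
For almost every $\omega$ there is $\lambda_0(\omega)$ such that for $\lambda\ge\lambda_0(\omega)$, $N=\lceil\log\lambda\rceil$, every $E\in\cI$ and every disk $P$,
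\[
\sup_P|D_N(\cdot,E)|\ge\exp(-N^{7/4}).
\]
\end{lemma}
\begin{proof}
We discard the frequencies excluded by Lemma~\ref{lem:bend} for some level hyperplane and some $\theta_\pm$. By the Borel--Cantelli lemma we may also assume that
\begin{equation}\label{eq:inhom}
\inf_{n\ne0}n^2\|nk\cdot\omega-c+c'\|>0
\end{equation}
whenever $k\cdot x\equiv c$ and $k\cdot x\equiv c'$ are level hyperplanes, possibly equal.

Suppose the conclusion fails along a sequence of triples $(\lambda,E,P)$ with $\lambda\to\infty$. We pass to subsequences freely. Let $P'$ be the dilate of $P$ by a large factor depending only on $V$. Since $|D_N|\le C^N$ in a fixed complex strip, Lemma~\ref{lem:cartan} gives
\begin{equation}\label{eq:small}
\sup_{P'}|D_N|\le\exp(-cN^{7/4}).
\end{equation}

Call a site $n\in[0,N)$ degenerate if $\sup_P|V(\cdot+n\omega)-E|\le\exp(-N^{1/4})$. Put $\delta=\exp(-N^{1/2})=\ep^{o(1)}$. By Lemma~\ref{lem:cartan} there is a set $Y\subset P'$, whose complement in $P'$ has measure $o(1)$, on which $|V(x+n\omega)-E|\ge\delta$ for all non-degenerate $n$. On $Y$, the determinant over the non-degenerate sites has modulus at least $(\delta/2)^N\ge\exp(-2N^{3/2})$. In view of \eqref{eq:small}, a degenerate site exists. By Lemma~\ref{lem:level}, two of them would give $\|nk\cdot\omega-c+c'\|\le\exp(-cN^{1/4})$ with $0<|n|<N$, contrary to \eqref{eq:inhom}. So there is exactly one.

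Shift the degenerate site to the origin, and call the shifted interval $I$. We may assume that the shifted disks approach a fixed level hyperplane, and we use the coordinates \eqref{eq:coords}. Then $E\to0$, and $P'$ contains a graph
\[
\xi=\xi_0+\zeta\cdot y,\qquad y\in[0,m+1]^{d-1},\qquad \xi_0\to0,\quad\zeta\to0 .
\]
We identify points of the graph with their coordinate $y$. We may assume that almost every $y$ belongs to $Y$ eventually, and that $\theta_\pm:=\mathbf 1_I(\pm1)$ are fixed. Consider the periodic function
\[
F=D_I/D_{I\setminus\{0\}}=V-E-\ep^2\sum_\pm\theta_\pm G_{I\setminus\{0\}}(\pm1,\pm1).
\]
By \eqref{eq:small}, $F=O(\ep^\infty)$ on $Y$, meaning that it is smaller than any power of $\ep$. Within complex distance $c\delta$ of $Y$, the function $F$ is holomorphic and $F-(V-E)=O(\ep^2/\delta)$.

We show that the tilt $\zeta$ is negligible. Fix $i$, and fix $y$ with $g_m(y)\ne0$ such that eventually $y+je_i\in Y$ for $0\le j\le m$. By periodicity, at the points $(\xi_0+\zeta\cdot y+j\zeta_i,y)$ we have $F=O(\ep^\infty)$ and $V-E=O(\ep^2/\delta)$. The $m$-th difference of $V$ over these points equals $\zeta_i^m(m!g_m(y)+o(1))$. Hence $\zeta_i=o(\delta)$. By Cauchy estimates, $\partial_\xi^mF=m!g_m(y)+o(1)$ on the segment containing the points. The $m$-th difference of $F$ now gives $\zeta_i=O(\ep^\infty)$.

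It follows that $F(\xi_0,y)=O(\ep^\infty)$ for almost every $y$. At these points, when $\theta_\pm=1$,
\[
G_{I\setminus\{0\}}(\pm1,\pm1)=\big(V(\xi_0\pm\alpha,y\pm\beta)-E\big)^{-1}+O(\ep^2\delta^{-3}).
\]
So \eqref{eq:flat} holds with $\xi=\xi_0$, contrary to the choice of $\omega$.
\end{proof}

Fix $a,b$, take $\tau,C_0$ from Proposition~\ref{prop:GSV}, and put
\[
C_1=\max(C_0,3/\tau),\qquad N_*=(\log\lambda)^{C_1}.
\]

\begin{prop}\label{prop:hyper}
For almost every $\omega$ satisfying \eqref{eq:DC} and all $\lambda\ge\lambda_0(\omega)$, the following holds. For $N\ge N_*$, $E\in\cI$ and any disk $P$, the estimate \eqref{eq:regular} holds outside a subset of $P$ of measure at most $\exp(-N^{\tau/3})$.
\end{prop}
\begin{proof}
We use induction on $N$, and first show that for every disk $P$,
\begin{equation}\label{eq:weak}
\mes_P\{x:\|G_N\|>\exp(N^\tau)\}\le N^{-d}.
\end{equation}
If $N'=\lfloor N^\tau\rfloor\ge N_*$, apply the inductive hypothesis for $N'$ to the disks $P+n\omega$, $0\le n<N$. Then \eqref{eq:weak} follows from Lemma~\ref{lem:cover}.

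Otherwise $N\le(\log\lambda)^C$, and we take $N'=\lceil\log\lambda\rceil$. By Lemmas~\ref{lem:base} and~\ref{lem:cartan}, $|D_{N'}|\ge\exp(-N'^{15/8})$ outside a set of measure $C\exp(-cN'^{1/8})$ in any disk. Where this holds, Cramer's rule gives
\[
|G_{N'}(m,n)|\le C^{N'}\exp(N'^{15/8})\,\ep^{|m-n|}.
\]
Since $N^\tau\ge(\log\lambda)^3$, Lemma~\ref{lem:cover} yields \eqref{eq:weak} again.

By \eqref{eq:weak} and Proposition~\ref{prop:GSV}(ii), every ball of radius $1/N$ in a hyperplane contains a point where $\log|D_N|\ge\cL-N^{1-\tau}$. By part (i), we can apply Lemma~\ref{lem:cartan} on this ball to $D_N\exp(-\cL-N^{1-\tau})$, with $K=2N^{1-\tau}$ and $M=N^{\tau/2}/2$. So the hypothesis of part (iii) holds outside a set of relative measure $C\exp(-cN^{\tau/2})$. We conclude by covering $P$ with such balls.
\end{proof}

\begin{cor}\label{cor:wegner}
There are $\kappa\in(0,1/4]$ and $t_1$, depending only on $V,a,b$, such that for $\omega,\lambda$ as above, real $t\ge t_1$, $t\le N\le L(t)^2$ and $E\in\R$,
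\[
\mes\cR_N(E,t)\le\exp(-t^\kappa).
\]
If $t\ge2N_*$, then also $\mes_P\cR_N(E,t)\le\exp(-t^\kappa)$ for every disk $P$.
\end{cor}
\begin{proof}
Replacing $E$ by the nearest point of $\cI$ enlarges $\cR_N(E,t)$, so we may assume $E\in\cI$. For $t\ge2N_*$, cover $[0,N)$ by intervals of length $\lfloor t\rfloor$. Proposition~\ref{prop:hyper} and Lemma~\ref{lem:cover} give $\mes_P\cR_N(E,t)\le N\exp(-\lfloor t\rfloor^{\tau/3})$. Averaging over the translates of $P$ gives the bound on $\T^d$.

For $t<2N_*$ we have $\ep\le\exp(-(t/2)^{1/C_1})$. The claim then follows from \eqref{eq:sublevel} and the inclusion
\begin{equation}\label{eq:sites}
\cR_N(E,t)\subset\bigcup_{0\le n<N}\{x:|V(x+n\omega)-E|\le e^{-t}+2\ep\}.
\end{equation}
\end{proof}

\section{Elimination of Double Resonances}\label{sec:elim}

Let $t$ be a large integer and $1\le N\le L(t)$. With $\kappa$ from Corollary~\ref{cor:wegner}, put
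\[
B=N+t,\qquad s=t^{\kappa/2},\qquad w=\exp(-t^\kappa/2),\qquad \eta=\eta_t=\exp(-s^{\kappa/2}).
\]
Any fixed power of $B$ is smaller than $\eta^{-1/2}$. Let $\cH=\cH(N,t,\ep,\omega)$ be the set of $h\in[0,1]^d$ such that, for some $E$ and $i$, the set $\pi_i(\tilde\cR_E\cap(\tilde\cR_E-h))$ contains a cube of side $\eta$. By \eqref{eq:sandwich}, (S1) and (S2),
\begin{equation}\label{eq:goodh}
h\in[0,1]^d\setminus\cH\quad\Longrightarrow\quad\sh\cR_N(E,t;h)\le\eta_t^{1/2}\ \text{ for all }E .
\end{equation}

\begin{prop}\label{prop:shifts}
Assume that $\mes\cR_N(E,t-2)\le w$ for all $E$. Assume also that there is a finite union of intervals $\cF\subset\R$, possibly empty, such that
\begin{gather}
\mes\cF+\mes\bigcup_{E\in\cF}\cR_N(E,t)\le\exp(-s^\kappa),\label{eq:F1}\\
\mes_P\cR_N(E,s)\le\exp(-s^\kappa)\quad\text{for all disks $P$ and all }E\notin\cF.\label{eq:F2}
\end{gather}
Then $\mes\cH<\eta^d$.
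\end{prop}
\begin{proof}
Put $\theta=\exp(-s^\kappa/d)$ and $K=e^{2s}$. Then $\theta$ is smaller than any fixed power of $\eta$, $\theta K\gg1$, and $K^dw\le\theta^2$.

We first divide the energy axis. Define a measure of total mass $2^d$ by
\[
\mu(Q)=\frac1N\int_{[0,2]^d}\#\big(\spec\tilde H_N(x)\cap Q\big)\,dx .
\]
By \eqref{eq:sandwich}, an interval of length $e^{-t}$ has mass at most $2^dw$. Grouping consecutive intervals of this length, we cover the bounded set $\{E:\tilde\cR_E\ne\emptyset\}$ by at most $C/w$ disjoint intervals $Q$ with
\[
w\le\mes Q+\mu(Q)\le Cw .
\]
By \eqref{eq:F1}, at most $C\theta^d/w$ of them are contained in $\cF$.

Fix $Q$ and a direction, say $i=1$, and write $x=(\xi,y)$. Let $\cH_Q$ be the part of $\cH$ arising from this direction and from energies $E\in Q$. Let $X=\tilde\cR(Q')$, where $Q'$ is the closed $2e^{-t}$-neighborhood of $Q$. This is a compact set of degree at most $B^C$, and $\mes X\le CNw\le w/\eta$. Let $\Gamma$ consist of the left endpoints of the components of the fibers $X_y$. Define a measure $\varsigma$, of mass at most $B^C$, by
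\[
\int\phi\,d\varsigma=\int\sum_{\xi:(\xi,y)\in\Gamma}\phi(\xi,y)\,dy .
\]
Put $X'=X+[-\eta^{-d-1}w,0]e_1$ and $f(h)=\varsigma(X'-h)$. Then $\mes X'\le\eta^{-C}w$.

Let $h\in\cH_Q$. The projection of $X\cap(X-h)$ has measure at least $\eta^{d-1}$. Outside a set of $y$ of measure $\eta^d$, the fiber $X_y$ has measure at most $\eta^{-d-1}w$. For such $y$, moving a point of $X\cap(X-h)$ to the left end of its component in $X_y$ gives a point of $\Gamma\cap(X'-h)$. Hence
\begin{equation}\label{eq:flarge}
f\ge\eta^d\quad\text{on }\cH_Q .
\end{equation}
Since $\|f\|_1\le\eta^{-C}w$, we obtain $\mes\cH_Q\le\eta^{-C}w$ for every $Q$.

Suppose now that there is $E\in Q\setminus\cF$. We claim that
\begin{equation}\label{eq:fourier}
|\hat\varsigma(k)|\le B^C\theta,\qquad k\in\R^d,\ \|k\|\ge K .
\end{equation}
By (S3) it suffices to bound $\int_\Omega e(\Phi(y))\,dy$. Here $\Phi(y)=k\cdot(\varphi(y),y)$, and $\varphi$ is a smooth function on an open set $\Omega$ whose graph lies in $\Gamma$ and has degree at most $B^C$. Let $\Omega_j$ be the set where $j$ is the first index with $|\partial_j\Phi|>1/\theta$, and let $\Omega_0$ be the rest of $\Omega$. By (S1), each line in the $j$-th direction meets $\Omega_j$ in at most $B^C$ intervals on which $\partial_j\Phi$ is monotone. By van der Corput's lemma, $\Omega_j$ contributes at most $B^C\theta$.

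By (S2) it remains to show that $\Omega_0$ contains no cube of side $\theta$. On such a cube $\Phi$ would vary by at most $d$, so the graph over it would lie within $d/K$ of a hyperplane. Take $c(\theta K)^{d-1}$ points of this graph at mutual distances at least $10d/K$, and project them to the hyperplane. The balls of radius $1/K$ about the projections, taken in the hyperplane, are disjoint. On them
\[
\dist(E,\spec H_N(x))\le Cw+C/K\le e^{-s}.
\]
They lie in a bounded region, so $\mes_P\cR_N(E,s)\ge c\theta^{d-1}>\theta^d$ for some disk $P$. This contradicts \eqref{eq:F2} and proves \eqref{eq:fourier}.

By Plancherel's theorem,
\[
\|f\|_2^2=\int|\hat\varsigma|^2|\widehat{\mathbf 1_{X'}}|^2\le B^C\big(K^d(\mes X')^2+\theta^2\mes X'\big)\le\eta^{-C}\theta^2w .
\]
With \eqref{eq:flarge} this gives $\mes\cH_Q\le\eta^{-C}\theta^2w$ whenever $Q\not\subset\cF$. Summing over $Q$ and over the directions, we get $\mes\cH\le\eta^{-C}(\theta^2+\theta^d)<\eta^d$.
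\end{proof}

For $N=1$ the set $\cH$ does not depend on $\ep$ or $\omega$, and we denote it by $\cH(1,t)$.

\begin{cor}\label{cor:potential}
For large $t$, $\mes\cH(1,t)<\eta_t^d$.
\end{cor}
\begin{proof}
Let $\cF$ be the $\exp(-s^{1/3})$-neighborhood of the finitely many values of $V$ on level hyperplanes. The first assumption of Proposition~\ref{prop:shifts} and \eqref{eq:F1} follow from \eqref{eq:sublevel}. For $E\notin\cF$, Lemma~\ref{lem:level} gives $\sup_P|V-E|\ge\exp(-Cs^{1/3})$. Then \eqref{eq:F2} follows from Lemma~\ref{lem:cartan}.
\end{proof}

For $N>1$ the set $\cH$ depends on the frequency, and we pass from $h$ to $n\omega$ by Lemma~\ref{lem:steep}. We write $\{n\omega\}$ for the representative of $n\omega$ in $[0,1)^d$.

\begin{lemma}\label{lem:freq}
Let $A$ be large in terms of $d$, and let $t$ be large. There is a set $\cE_{t,\ep}\subset[0,1]^d$ of measure at most $t^{-4}$ with the following property. If $\omega\notin\cE_{t,\ep}$ and $\cH=\cH(N_t,t,\ep,\omega)$ has measure less than $\eta_t^d$, then $\{n\omega\}\notin\cH$ for $\ell_t\le n\le2L(t)$.
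\end{lemma}
\begin{proof}
Let $S$ be the set of $(\omega,h)$ such that $h\in\cH$ and $\cH$ contains no cube of side $\eta_t$. By (S1) and (S2), $S$ has degree at most $N_t^C$ and measure at most $N_t^C\eta_t<\eta_t^{1/2}$, with $C=C(d)$. Let $\cE_{t,\ep}$ be the set of $\omega$ with $(\omega,\{n\omega\})\in S$ for some $n$ in the stated range. For each $n$, the points $(\omega,\{n\omega\})$ lie on $n^d$ planes $h=n\omega-j$, $j\in\Z^d$. Lemma~\ref{lem:steep} with $\delta=200/\ell_t$ gives
\[
\mes\cE_{t,\ep}\le N_t^{C-A}+(2L(t))^{d+1}N_t^{C+A}\eta_t^{1/(4d)}\le t^{-4}.\qedhere
\]
\end{proof}

\section{From the Potential to the Inductive Conditions}\label{sec:verify}

\subsection{Analytic Potentials}

\begin{prop}\label{prop:analytic}
Let $V$ be multi-frequency and analytic, and fix $a,b$. There are constants $A,\sigma,t_0$ and, for large $\lambda$, sets $\cE_\lambda\subset\T^d$ with $\mes\cE_\lambda\le(\log\lambda)^{-2}$, such that the following holds. For almost every $\omega$ satisfying \eqref{eq:DC}, conditions {\rm(A)--(E)} hold with $T=\lfloor\log\lambda\rfloor$ whenever $\lambda\ge\lambda_0(\omega)$ and $\omega\notin\cE_\lambda$. The set $\{(\lambda,\omega):\omega\in\cE_\lambda\}$ is Borel.
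\end{prop}
\begin{proof}
Take $\omega$ and $\lambda$ as in Proposition~\ref{prop:hyper}. Condition (B) is part of Corollary~\ref{cor:wegner}. For (A) and (C) we use a standard consequence of \eqref{eq:DC}: every orbit segment of length $r^{-C}$ meets every cube of side $r\le1/2$.

By \eqref{eq:sandwich} and Corollary~\ref{cor:wegner}, $[0,1]^d\setminus\tilde\cR_E$ has measure at least $1/2$. By (S2) it contains a cube of side $N^{-C}$. This gives (C).

For (A) it is enough to find a cube of phases, of side $t^{-C}$, on which $[0,10t)$ is a $t$-barrier. Suppose first that $t<N_*$. By \eqref{eq:sublevel}, for a suitable $\delta=t^{-C}$ there is a phase with $|V(x+n\omega)-E|>2\delta$ for $0\le n<10t$. The lower bound $\delta$ persists on a cube of side $c\delta$. Since $\ep\le\delta/10$, a solution satisfies $|\psi(n)|\le\frac15\max_\pm|\psi(n\pm1)|$ at these sites. Iterating this bound gives the barrier.

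Suppose next that $t\ge N_*$. Put $N=10t$ and take $\tilde V$ with accuracy $e^{-2N}$. By Proposition~\ref{prop:hyper} and the resolvent identity, the set of $x\in[0,1]^d$ where $|\tilde G_N(m,n)|\le2e^{N/10-|m-n|}$ for all $m,n$ has measure at least $1/2$. It has degree at most $N^C$, so it contains a cube of side $N^{-C}$. On this cube $|G_N(m,n)|\le3e^{N/10-|m-n|}$, and \eqref{eq:poisson} at the two middle sites gives the barrier. We now fix $A$ large enough for (A), (C) and Lemma~\ref{lem:freq}.

Choose $C_2>1$ so that $t^{\kappa/2}\ge2N_*$ for $t\ge T_1:=T^{C_2}$, and define
\[
\cE_\lambda=\bigcup_{1\le n\le3L(T_1)}\big\{\omega:\{n\omega\}\in\cH(1,T-2)\big\}\ \cup\ \bigcup_{t\ge T_1}\cE_{t,\ep}.
\]
The map $\omega\mapsto n\omega$ preserves measure. So Corollary~\ref{cor:potential} and Lemma~\ref{lem:freq} give $\mes\cE_\lambda\le(\log\lambda)^{-2}$. For fixed $T$, each set in the union is semialgebraic in $(\ep,\omega)$, which gives the Borel property.

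Let $\omega\notin\cE_\lambda$ and fix $\sigma<\kappa^2/(4C_2)$. By \eqref{eq:goodh},
\[
\sh\cR_1(E,T-2;n\omega)\le\eta_{T-2}^{1/2},\qquad1\le n\le3L(T_1).
\]
This implies (E). For $T\le t<T_1$, the inclusion \eqref{eq:sites} covers the set in (D) by $N_t^2$ translates of these sets, and $N_t^2\eta_{T-2}^{1/2}\le\exp(-t^\sigma)$. For $t\ge T_1$, Corollary~\ref{cor:wegner} shows that Proposition~\ref{prop:shifts} applies with $N=N_t$ and $\cF=\emptyset$. Then (D) follows from Lemma~\ref{lem:freq} and \eqref{eq:goodh}.
\end{proof}

\subsection{Random Smooth Perturbations}
Now let $\omega$ be Diophantine and $V=V_0+W$, as in Theorem~\ref{thm:B}. For a large integer $t$ put
\[
M=L(t)^2,\qquad r=\exp(-t^{1/3}).
\]
By \eqref{eq:DC}, for any $x$ the points $x+n\omega$, $|n|\le M$, are $r$-separated in the sup-norm.

\begin{lemma}\label{lem:wegner}
Fix $q$, $E$, $\ep$, phases $x_1,\dots,x_q$, and intervals $I_1,\dots,I_q\subset[-M,M]$. Assume that the points $x_j+n\omega$, $n\in I_j$, $1\le j\le q$, are $r$-separated. Then
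\[
\mathbb P\big(\dist(E,\spec H_{I_j}(x_j))\le2e^{-t}\text{ for all }j\big)\le e^{-qt+o(t)},
\]
where the $o(t)$ term depends only on $t$, $q$ and $d$.
\end{lemma}
\begin{proof}
Denote the points by $z_i$; there are at most $r^{-d}$ of them. Let $F$ be the Fej\'er kernel on $\T^d$ of order $K=\lceil r^{-d}\rceil$. Then $F(0)=K^d$ and $F(z_i-z_j)\le K^{d-2}/(4r^2)$ for $i\ne j$. By diagonal dominance, the matrix $(F(z_i-z_j))$ is bounded below by the identity. With $\theta=e^{-\log^2(2+K)}=e^{-o(t)}$, we get from \eqref{eq:W}
\[
\operatorname{Var}\sum_ic_iW(z_i)\ge\theta^2\sum_{|k|<K}\Big|\sum_ic_ie(k\cdot z_i)\Big|^2\ge\theta^2\sum_{i,j}c_ic_jF(z_i-z_j)\ge\theta^2\sum_ic_i^2 .
\]
So $(W(z_i))$ has the law of $(\theta X_i+X_i')$, where the $X_i$ are independent standard Gaussians and $(X_i')$ is independent of them.

Condition on $(X_i')$ and on the deviations of the $X_i$ from their means over the $q$ orbit segments. These means remain independent Gaussians, with variances $1/|I_j|$. Each mean, multiplied by $\theta$, translates the spectrum of the corresponding $H_{I_j}(x_j)$. Hence the probability is at most $\prod_j\big(4|I_j|^{3/2}e^{-t}/\theta\big)$.
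\end{proof}

\begin{lemma}\label{lem:random}
Almost surely there is $t_1$ such that the following hold for all integers $t\ge t_1$, all $\ep\in(0,1]$, all $E\in\R$, and intervals contained in $[-M,M]$.

\smallskip\noindent(a) At no phase are there $d+3$ disjoint $t$-resonant intervals.

\noindent(b) $\mes\cR_I(E,t)\le\exp(-t^{1/3}/4)$.

\noindent(c) If $I\cap I'=\emptyset$, then $\sh\big(\cR_I(E,t)\cap\cR_{I'}(E,t)\big)\le\exp(-t^{1/3}/4)$.
\end{lemma}
\begin{proof}
We round real parameters to a grid of mesh $e^{-t}/t$. Once $t$ is large in terms of the Lipschitz norm of $V$, only $|E|\le t$ matters, and rounding changes $\dist(E,\spec H_I)$ by at most $e^{-t}$. Each rounded parameter takes $e^{t+o(t)}$ values, and there are $e^{o(t)}$ choices of intervals.

(a) There are $d+2$ parameters $(x,E,\ep)$, and Lemma~\ref{lem:wegner} applies with $q=d+3$. So the rounded event has probability at most $e^{-t+o(t)}$, and the Borel--Cantelli lemma applies.

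(c) Fix a direction $i$. Call a triple $(y_1,y_2,y_3)\in(\T^{d-1})^3$ separated if $\|y_j-y_l-n\pi_i\omega\|\ge r$ for $j\ne l$ and $|n|\le2M$. The other triples have measure at most $CMr^{d-1}$, which is small because $d\ge2$. Call a separated triple bad if there are disjoint $I,I'$, grid values $E,\ep$, and grid points $x_j$ on the circles $\pi_i^{-1}(y_j)$, such that all six operators $H_I(x_j)$, $H_{I'}(x_j)$ have an eigenvalue within $2e^{-t}$ of $E$.

Here there are five parameters, and Lemma~\ref{lem:wegner} applies with $q=6$. So each triple is bad with probability at most $e^{-t/2}$. By Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma, almost surely the bad triples have measure at most $e^{-t/4}$ for large $t$. Every separated triple of points of $\pi_i(\cR_I\cap\cR_{I'})$ is bad. Therefore
\[
\big(\mes\pi_i(\cR_I\cap\cR_{I'})\big)^3\le e^{-t/4}+CMr^{d-1},
\]
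which gives (c).

(b) Argue as in (c) with triples of points of $\T^d$ and a single interval. There are now two parameters $(E,\ep)$, and $q=3$. This gives $(\mes\cR_I)^3\le e^{-t/4}+CMr^d$.
\end{proof}

\begin{prop}\label{prop:random}
Let $\sigma=1/4$ and $2^A\ge40(d+3)$. Almost surely there are $t_0$ and $\ep_0>0$ such that {\rm(A)--(E)} hold for all $T\ge t_0+2$ and all $\ep\le\ep_0$.
\end{prop}
\begin{proof}
Take $t_0\ge t_1$ large. Condition (B) follows from part (b) of Lemma~\ref{lem:random}, and conditions (D) and (E) follow from part (c). Condition (C) follows from part (a), applied to $d+3$ consecutive intervals of length $N$.

We prove (A) by induction on $t$. Let $t_0\le t<6t_0$. By (a), among $d+3$ consecutive disjoint pairs of adjacent sites there is a pair $j,j+1$ at which $|V(x+n\omega)-E|>e^{-t_0}$. For a solution $\psi$ we get
\[
|\psi(j)|+|\psi(j+1)|\le4\ep e^{t_0}\|\psi\|_\infty\le e^{-t}\|\psi\|_\infty,
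\]
provided $\ep\le\ep_0:=e^{-7t_0}/4$.

Let $t\ge6t_0$, $s=\lfloor t/6\rfloor$ and $\ell=(3s)^A$. Since $t^A\ge2^A\ell$, an interval of length $t^A$ contains $d+3$ disjoint intervals of length $40\ell$. By (a) at level $s$, after a shift of the phase, one of them, say $J$, has no $s$-resonant subinterval. Suppose $I=[m-\ell-1,m+\ell+1]\subset J$. By the inductive hypothesis, a $3s$-barrier separates $m$ from each end of $I$. Lemma~\ref{lem:barrier} and \eqref{eq:poisson} give
\[
|\psi(m)|\le2e^{-s}\max_\pm|\psi(m\pm(\ell+2))| .
\]
Starting from the two middle sites of $J$, we can iterate this eight times. Since $2(2e^{-s})^8\le e^{-t}$, the interval $J$ is a $t$-barrier.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $b=d+1$, and let $\Omega_a$ be the set of frequencies satisfying \eqref{eq:DC}. Then $\mes\Omega_a\to1$ as $a\to0$. By Proposition~\ref{prop:analytic} and Theorem~\ref{thm:C}, for almost every $\omega\in\Omega_a$ the spectrum is an interval whenever $\lambda\ge\lambda_0(\omega)$ and $\omega\notin\cE_\lambda$.

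(a) Consider the set of $\omega\in\Omega_a\setminus\cE_\lambda$ with disconnected spectrum. Its indicator tends to zero almost everywhere as $\lambda\to\infty$, so its measure tends to zero. Also $\mes\cE_\lambda\to0$. It remains to let $a\to0$.

(b) We have $\int^\infty\mes\cE_\lambda\,d\lambda/\lambda<\infty$. By Fubini's theorem, $\{\lambda:\omega\in\cE_\lambda\}$ has finite logarithmic measure for almost every $\omega$. We conclude by letting $a\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take a realization of $W$ as in Proposition~\ref{prop:random}, and fix $T\ge\max(T_0,t_0+2)$. By Theorem~\ref{thm:C}, the spectrum is an interval for all $\ep\le\min(\ep_0,e^{-T})$.

For each $\lambda$, the potentials with connected spectrum form a closed set in the uniform norm. So the set in the last assertion is an $F_\sigma$ subset of $C^r$. We have shown that all its translates have full measure for the law of $W$. This remains true after conditioning the law on a compact subset of $C^\infty(\T^d)$ of positive probability.
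\end{proof}

\section{Two Examples}\label{sec:ex}

In this section $\omega$ is any Diophantine frequency, with $\omega_1\in(0,1)$.

\begin{prop}\label{prop:ex1}
The multi-frequency potential
\[
V(x)=(\cos2\pi x_1-\cos\pi\omega_1)(2+\cos2\pi x_2)
\]
has a spectral gap containing $0$ for all large $\lambda$.
\end{prop}
\begin{proof}
Since $\min V<0<\max V$, it suffices to invert $H_\lambda(x)$. The first factor of $V$ has simple zeros at $\pm\omega_1/2$, with opposite slopes. Fix a small $r>0$, and pair the site $n$ with $n+1$ whenever $\|x_1+n\omega_1+\omega_1/2\|\le r$. Distinct pairs are disjoint and not adjacent. On a pair the operator is
\[
\begin{pmatrix}\alpha&-1\\-1&\beta\end{pmatrix},\qquad\alpha\beta\le0,\quad c|\alpha|\le|\beta|\le C|\alpha| .
\]
Its inverse has norm at most $(1+|\alpha|+|\beta|)/(1+|\alpha\beta|)\le C$. At unpaired sites $|V|\ge c$, so the restriction of $H_\lambda(x)$ to them has an inverse of norm $O(1/\lambda)$. The Schur complement on the paired sites is thus the direct sum of the matrices above plus $O(1/\lambda)$, and it is invertible.
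\end{proof}

\begin{prop}\label{prop:ex2}
For a residual set of $V\in C^1(\T^d)$, the spectrum has gaps for an unbounded set of couplings.
\end{prop}
\begin{proof}
For each $\lambda_1$, the set of $V$ having a gap for some $\lambda>\lambda_1$ is open. We show that it is dense. Subtracting a constant and making a $C^1$-small change near a minimum, we may assume that $V\ge0$ and that $V=0$ on a ball. Let $0\le\chi\le1$ be smooth, supported in this ball, and equal to one on a smaller ball. Choose $n_0$ so that every orbit segment of length $n_0$ meets the smaller ball.

Take $k\in\Z^d$ with $\alpha=\{k\cdot\omega\}\in(0,1/(100n_0))$. Let $0\le\phi\le1$ be smooth on $\T$, equal to one for $\|\xi\|\le n_0\alpha$ and to zero for $\|\xi\|\ge2n_0\alpha$. Put $f(x)=\chi(x)\phi(k\cdot x)$. Along any orbit, the visits to the strip $\{\|k\cdot x\|<3n_0\alpha\}$ form clusters of at most $6n_0$ consecutive sites. Distinct clusters are at least $90n_0$ apart, and each contains a site where $f=1$.

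Fix a small $\eta>0$, and let $\ep$ be small in terms of $\eta$. By the Neumann series, the entries of $R=\eta(H(x)+\eta)^{-1}$ satisfy
\[
c(c\ep)^{|m-n|}\le R(m,n)\le C(C\ep)^{|m-n|},
\]
with constants depending on $\eta$. For $x$ in the strip, let $\mu_1\ge\mu_2\ge0$ be the two largest eigenvalues of the matrix
\[
\big(f(x+m\omega)R(m,n)f(x+n\omega)\big)_{|m|,|n|\le6n_0}.
\]
They are the same at all points of a cluster. As $\ep\to0$ this matrix tends to $\operatorname{diag}(f(x+n\omega)^2)$ in $C^1$. So for small $\ep$ we have $\mu_1\ge1/2$, and the function $g=2f^2/(\mu_1+\mu_2)$, extended by zero, has Lipschitz norm bounded independently of $\eta$ and $\ep$.

Hopf's inequality \cite{Hop63} says that for a kernel with values in $[m_0,m_1]$, $m_0>0$, integrated against any measure, $\mu_2\le\mu_1(m_1-m_0)/(m_1+m_0)$. Hence
\[
\Delta:=\frac{\mu_1-\mu_2}{\mu_1+\mu_2}\ge c\ep^{12n_0}.
\]
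The operator $g^{1/2}Rg^{1/2}$ differs by $O(\ep^{90n_0})$ from the direct sum of its cluster blocks. The two largest eigenvalues of each block are $1\pm\Delta$. So $1$ is not in the spectrum of this operator, and there is spectrum above $1$. By the Birman--Schwinger principle, $-\eta$ lies in a gap of the rescaled operator with potential $V-\eta g$. The gap survives a slight mollification of $g$, and the resulting perturbation of $V$ has $C^1$ norm $O(\eta)$.
\end{proof}

\end{document}
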